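\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}
\newtheorem{mtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algorithm}[lemma]{Algorithm}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fits}{\{-1,1\}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\val}{\mathrm{val}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}

\title{A Black-Box Equivalence Between Search and Refutation\\ for (Semi)random CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

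\begin{document}
\maketitle

\begin{abstract}
The best algorithms for refuting random constraint satisfaction problems (CSPs) and for finding good assignments need essentially the same number of constraints. Anderson, Manohar and Xu recently related the known algorithms for the two tasks, and pointed out that no reduction explains the coincidence.

We give reductions in both directions. They treat the given algorithm as a black box and, at constant accuracy, change the size of the instance by only a constant factor. For every predicate of Fourier degree $d$, finding near-optimal assignments on most hypergraphs, for all choices of literals, is equivalent to strongly refuting $d$-XOR on most hypergraphs. If the assignment must come with a certificate, the problem is equivalent to the standard problem of strongly refuting random $d$-XOR. A version for weak refutation shows that Feige's hypothesis follows from hardness for worst-case signs on a random hypergraph.

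These results rest on a theorem about arbitrary function classes. Any algorithm that refutes $m$ random labels yields an agnostic learner with the \emph{same} number $m$ of samples, where the reduction of Kothari and Livni uses $m^3$. As an application, we decode \emph{every} binary linear code of dimension $n$ and length $n^{1+\gamma}$ from random noise, up to an $o(1)$ fraction of the coordinates, in time $2^{O(n/\log\log n)}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Random CSPs pose two algorithmic tasks. In \emph{refutation}, the input is uniformly random, and the algorithm must certify that no assignment is good. In \emph{search}, the input has a good assignment, and the algorithm must find one. For constraints of arity $k$ on $n$ variables, the best algorithms for both tasks take time $n^{O(\ell)}$ when given about $\ell\,(n/\ell)^{k/2}$ constraints~\cite{AOW15,RRS17,GKM22,FPV15,BHLM26}.

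\parhead{Is there a reduction?}
Anderson, Manohar and Xu~\cite{AMX26} observe that this agreement is not known to follow from any reduction. They show that the known algorithms can be made to output a \emph{certifiably $\eps$-optimal solution}: an assignment, together with a certificate that no other assignment beats it by more than $\eps$. They also achieve this guarantee when the hypergraph is random and an adversary then picks the literals. Their proof works with Sum-of-Squares certificates, so it would not apply to a better refutation algorithm found by other means.

Search-to-decision reductions for planted CSPs do treat the given algorithm as a black box. They turn a distinguisher for $m$ constraints into a solver for $O(m^3)$~\cite{App13} or $\tilde O(mn^2)$~\cite{TV25} constraints; see~\cite{BSV19,BRT25} for noisy XOR. A polynomial loss cannot explain why two thresholds are equal.

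We prove equivalences that lose only a constant factor. An instance $\Psi$ of $\CSP(P)$, for a predicate $P\colon\Fits^k\to\{0,1\}$, consists of a \emph{hypergraph} $\cH=(C_1,\dots,C_m)\in([n]^k)^m$ and \emph{literals} $a_1,\dots,a_m\in\Fits^k$. We write $\Psi(x)$ for the fraction of $j$ with $P(a_j\odot x|_{C_j})=1$, and $\val(\Psi)=\max_x\Psi(x)$. It is convenient to define refutation for a general class of functions.

\begin{definition}[Bias]
Let $\cF$ be a class of functions $X\to[-1,1]$. For points $u\in X^m$ and labels $b\in\Fits^m$, let
\[\bias(u,b)=\sup_{f\in\cF}\frac1m\sum_{t=1}^m b_tf(u_t).\]
In \emph{$d$-XOR}, we have $X=[n]^d$, and $\cF$ consists of the maps $C\mapsto x_C=\prod_i x_{C_i}$ for $x\in\Fits^n$. Here $u$ is the hypergraph, and the value of the instance is $(1+\bias)/2$.
\end{definition}

\begin{definition}[Refuting and solving on a hypergraph]\label{def:on}
A randomized algorithm \emph{$\eps$-refutes on $u$} if
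\begin{enumerate}
\item for every $b$ with $\bias(u,b)>\eps$, it accepts $(u,b)$ with probability at most $1/4$, and
\item for uniformly random $b$, it accepts $(u,b)$ with probability at least $2/3$.
\end{enumerate}
An algorithm \emph{$\eps$-solves $\CSP(P)$ on $\cH$} if, for every choice of literals, with probability at least $0.9$ it outputs $\hat x$ with $\Psi(\hat x)\ge\val(\Psi)-\eps$.
\end{definition}

In Theorems~\ref{thm:search}--\ref{thm:weak}, $k$ and $d$ are constants, $n$ is large, and all instances have $\poly(n)$ constraints.

\begin{mtheorem}[Search is equivalent to refutation]\label{thm:search}
Let $P$ be a $k$-ary predicate of Fourier degree $d\ge1$. Let $\eps\le 1/10$ and $m\ge n/\eps^2$, and let $L\ge\eps^{-2}$ be an integer.
\begin{enumerate}
\item Suppose a time-$T$ algorithm $\eps$-refutes $d$-XOR on all but a $\delta$ fraction of the hypergraphs with $dn$ variables and $m$ edges. Then an algorithm with time $T\cdot\poly(n)+n^{O(1/\eps^2)}$ can $O_k(\eps)$-solve $\CSP(P)$ on all but an $O_k(\delta/\eps+e^{-m})$ fraction of the hypergraphs with $n$ variables and $Lm$ edges.
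\item Suppose a time-$T$ algorithm $\eps$-solves $\CSP(P)$ on all but a $\delta$ fraction of the hypergraphs with $n$ variables and $m$ edges. Then an algorithm with time $O_k(T)+\poly(n)$ can $O_k(\eps)$-refute $d$-XOR on all but a $10\delta$ fraction of the hypergraphs with $n$ variables and $m$ edges.
\end{enumerate}
\end{mtheorem}

The assumption $m\ge n/\eps^2$ costs only a constant factor, since below this scale random instances have bias larger than $\eps$. The first item applies in particular to planted instances on a random hypergraph, whatever the planting distribution.

Refutation is usually required to be sound on every hypergraph, including the rare bad ones. Call an algorithm a \emph{sound $\eps$-refuter} if it never accepts an instance of bias above $\eps$. This stronger requirement corresponds exactly to adding a certificate to the assignment.

\begin{mtheorem}[Certified search is equivalent to sound refutation]\label{thm:cert}
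Let $P,d,\eps,m,L$ be as in Theorem~\ref{thm:search}.
\begin{enumerate}
\item Suppose a time-$T$ sound $\eps$-refuter accepts a uniformly random $d$-XOR instance with $dn$ variables and $m$ constraints with probability at least $1/\poly(n)$. Then there is an algorithm with time $T\cdot\poly(n)+n^{O(1/\eps^2)}$ with the following guarantee. On all but an $e^{-n}$ fraction of the hypergraphs with $n$ variables and $Lm$ edges, and for all literals, it outputs a certifiably $O_k(\eps)$-optimal solution of $\CSP(P)$ with probability $1-o(1)$.
\item Suppose a time-$T$ algorithm outputs a certifiably $\eps$-optimal solution with probability $1-o(1)$ on uniformly random instances of $\CSP(P)$ with $n$ variables and $m$ constraints. Then there is a sound $O_k(\eps)$-refuter for $d$-XOR, with time $\poly(T,n)$, that accepts random instances of that size with probability $1-o(1)$.
\end{enumerate}
\end{mtheorem}

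Thus the problem studied in~\cite{AMX26} has the same threshold as random XOR refutation, wherever that threshold lies. An improvement for either problem, by any method, improves the other.

\parhead{Weak refutation and Feige's hypothesis.}
Feige's hypothesis~\cite[Hypothesis 2]{Fei02} concerns a weaker task. It says that for all constants $\eta,\Delta>0$, no polynomial-time algorithm accepts most 3-SAT formulas with $\Delta n$ clauses while never accepting a formula of value at least $1-\eta$. Weak refutation corresponds to search on nearly satisfiable instances.

\begin{mtheorem}[Weak refutation]\label{thm:weak}
Fix $\eta\in(0,1)$ and $0<\theta\le\eta/30$. Let $m\ge n$, and let $L\ge\theta^{-2}$ be an integer. Suppose a time-$T$ algorithm $(1-\eta)$-refutes $d$-XOR on a $1-o(1)$ fraction of the hypergraphs with $n$ variables and $m$ edges. Then there is an algorithm with time $T\cdot\poly(n)$ with the following guarantee. On a $1-o(1)$ fraction of the hypergraphs with $n$ variables and $Lm$ edges, and for all signs that give value at least $1-\theta$, it finds an assignment of value $1-O_{d,\eta}(\theta)$ with probability $1-o(1)$.
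\end{mtheorem}

The converse is immediate: a solver that reaches value $2/3$ gives a $(1-2\theta)$-refuter, which accepts when the solver falls short of $2/3$. We also obtain a reduction from worst-case signs to Feige's hypothesis.

\begin{corollary}\label{cor:feige}
If Feige's hypothesis is false, then there are constants $\theta,\Delta>0$ and a randomized polynomial-time algorithm with the following guarantee. On a $1-o(1)$ fraction of the hypergraphs with $\Delta n$ edges, it finds an assignment of value $0.99$ for \emph{every} 3-XOR instance of value at least $1-\theta$.
\end{corollary}

\parhead{Refutation vs.\ learning.}
The proofs go through a statement that does not involve CSPs. An \emph{online predictor} is given $u\in X^m$. In round $t$ it outputs $p_t\in[-1,1]$ and then sees $b_t$. Its \emph{regret} is $m\cdot\bias(u,b)-\sum_tp_tb_t$. Cover's theorem~\cite{Cov65} says that the best achievable regret is $m\cdot\E_b\,\bias(u,b)$, the Rademacher complexity. We show that the best \emph{efficiently achievable} regret is the best \emph{efficiently certifiable} bound on this quantity.

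\begin{mtheorem}[Learning is equivalent to refutation]\label{thm:learn}
Let $\cF$ be any class, let $\eps\le1$ and $m\ge100/\eps^2$, and let $R$ be a randomized algorithm.
\begin{enumerate}
\item If $R$ $\eps$-refutes on $u$, then an online predictor making $\poly(m)$ calls to $R$ has, for every $b$, regret at most $\eps m+9\sqrt m$ with probability $1-2^{-m}$. Conversely, a predictor that has regret at most $\eps m$ with probability $3/4$ for every $b$ yields an algorithm that $(\eps+3/\sqrt m)$-refutes on $u$.
\item Let $\mathcal D$ be a distribution on $X\times\Fits$. Suppose $R$ $\eps$-refutes on the points of $m$ samples from $\mathcal D$ with probability $1-\delta$. Then from $m$ samples we can output $h\colon X\to[-1,1]$, computable with $\poly(m)$ calls to $R$, with
\[\E_h\,\E_{(v,c)\sim\mathcal D}[c\,h(v)]\ \ge\ \sup_{f\in\cF}\E_{(v,c)\sim\mathcal D}[c\,f(v)]-\eps-10/\sqrt m-2\delta .\]
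Conversely, an $m$-sample learner with expected excess at most $\eps$ for every $\mathcal D$ yields an algorithm that $5\eps$-refutes on every $u\in X^{\lceil m/\eps\rceil}$.
\end{enumerate}
\end{mtheorem}

That learning implies refutation is well known~\cite{DLS14}. Reductions in the other direction were given by Vadhan~\cite{Vad17} and by Kothari and Livni~\cite{KL18}, and the latter uses $O(m^3/\eps^2)$ samples. These works need soundness only against i.i.d.\ labeled examples, whereas we use soundness against every label string, as is standard for CSPs. Under the weaker assumption a polynomial loss is unavoidable. For the class of all Boolean functions on $[N]$ and uniform points, collisions detect constant correlation from $O(\sqrt N)$ samples, while learning needs $\Omega(N)$.

Earlier efficient versions of Cover's theorem~\cite{CS11,RSS12} need an optimization oracle, or a relaxation whose value is stable under changing a label. The learner of~\cite{BM16} needs a convex relaxation. A black-box refuter offers none of these.

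\parhead{Worst-case hypergraphs.}
For linear equations, refutation also implies planted search when the left-hand sides are arbitrary. Let $\chi_x(a)=(-1)^{\langle a,x\rangle}$ for $a,x\in\F_2^n$, and let $\cF=\{\chi_x\}$.

\begin{mtheorem}[Semirandom search]\label{thm:semi}
Let $X\subseteq\F_2^n$, $\eps\le1$ and $m\ge100/\eps^2$. Suppose a time-$T$ algorithm $\eps$-refutes on every $u\in X^m$. Let $M=Lm$ for an integer $L\ge30\ln M$. Let $a_1,\dots,a_M\in X$ and $x^*\in\F_2^n$ be arbitrary, and let $b_j=\chi_{x^*}(a_j)\xi_j$, where the $\xi_j$ are independent signs with known mean $\rho>0$. Given the pairs $(a_j,b_j)$, in time $T\cdot\poly(M,n)$ and with probability $1-1/M$ we can find $\hat x$ such that $\chi_{\hat x}(a_j)=\chi_{x^*}(a_j)$ for all but a $16\eps/\rho$ fraction of $j$.
\end{mtheorem}

Kothari, Lin and Manohar~\cite{KLM26} recently gave a refuter for arbitrary systems of $n^{1+\gamma}$ equations. They note that the matching search algorithm of Lyubashevsky~\cite{Lyu05} relies on the left-hand sides being random. Our reductions remove this restriction.

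\begin{corollary}\label{cor:lpn}
Fix $\gamma,\rho>0$. The following can be done in time $2^{O(n/\log\log n)}$.
\begin{enumerate}
\item Decode any binary linear code of dimension $n$ and length $n^{1+\gamma}$ from independent errors of rate $(1-\rho)/2$, finding with high probability a codeword at relative distance $o(1)$ from the one sent.
\item Agnostically (and improperly) learn parities on $n$ bits under any distribution, from $n^{1+\gamma}$ samples, with expected excess error $o(1)$.
\end{enumerate}
\end{corollary}

For comparison, the distribution-free learner of~\cite{KMV08} uses $2^{O(n/\log n)}$ samples and time.

\parhead{The repair lemma.}
Our main tool reads an arbitrary string one symbol at a time and edits it into a string that the refuter accepts. Each edit is paid for by correctly predicting the input. A string of large bias is far from every accepted string, so on such a string the predictions must be good.

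The outline of the editing procedure comes from work on coin tossing and computational concentration of measure~\cite{KKR18,MM19,EMM20}: estimate the conditional acceptance probability, and overwrite a symbol when it is much worse than the best one. Those works bound the number of edits on a \emph{random} input. What is new here is a bound for \emph{every} input, in terms of explicit predictions. We obtain it by tying the threshold for editing to a gambler's capital, in the spirit of defensive forecasting~\cite{VTS05}.

\parhead{What remains open.}
The search problem in Theorem~\ref{thm:search} allows all choices of literals. We do not show that solving only \emph{randomly} planted instances implies refutation. We also do not obtain soundness on every hypergraph from a solver that gives no certificate.

\medskip
Section~\ref{sec:prelims} collects standard facts. Section~\ref{sec:repair} proves the repair lemma and Theorem~\ref{thm:learn}. Section~\ref{sec:equiv} proves Theorems~\ref{thm:search} and~\ref{thm:cert}. Sections~\ref{sec:weak} and~\ref{sec:semi} treat weak refutation and worst-case hypergraphs.

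\section{Preliminaries}\label{sec:prelims}

A random hypergraph is a sequence of independent uniform tuples. We set $\sgn(0)=1$, and write $\mathrm{dist}$ for Hamming distance.

\subsection{Concentration}

\begin{fact}[Azuma--Hoeffding]\label{fact:azuma}
Suppose that, given the past, each of $Y_1,\dots,Y_m$ has mean zero and lies in an interval of length $c$. Then $\Pr[\sum_tY_t\ge\lambda]\le\exp(-2\lambda^2/(c^2m))$.
\end{fact}

\subsection{Constraint satisfaction problems}

Write $P(z)=\sum_{S\subseteq[k]}\hat P(S)z_S$ and $\mu=\hat P(\emptyset)$. The \emph{degree} of $P$ is the largest $|S|$ with $\hat P(S)\ne0$. Every nonzero coefficient has $|\hat P(S)|\ge2^{-k}$, and $\sum_S|\hat P(S)|\le2^{k/2}$.

A polynomial of degree $d$ in $n$ variables is \emph{$c$-smooth} if every monomial of degree $i$ has a coefficient of absolute value at most $c\,n^{d-i}$. Dense CSPs can be approximated through the following result.

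\begin{fact}[\cite{AKK99}]\label{fact:akk}
For constants $c$ and $d$, there is a deterministic algorithm with time $n^{O(1/\eps^2)}$ that maximizes a $c$-smooth polynomial of degree $d$ over $\{0,1\}^n$ to within an additive $\eps n^d$.
\end{fact}

\section{Every Refutation Algorithm Is a Predictor}\label{sec:repair}

In this section, we prove the repair lemma and deduce Theorem~\ref{thm:learn}. We also use the lemma to amplify the success probability of a refuter. A \emph{score} on a finite set $Z$ is a function $s\colon Z\to\R$ that has mean zero under the uniform distribution and satisfies $\max s-\min s\le1$.

\begin{lemma}[Repair lemma]\label{lem:repair}
Let $R$ be a randomized algorithm that accepts a uniformly random input from $Z^m$ with probability at least $\beta$. Let $\Lambda=\ln(4/\beta)$, and assume $m\ge4\Lambda$. There is an online algorithm that in round $t$ announces a score $s_t$, then reads $z_t\in Z$, and then outputs $z'_t\in Z$. It makes $\poly(m,|Z|,1/\beta,\log(1/\delta))$ calls to $R$. However the $z_t$ are chosen, even adaptively, with probability at least $1-\delta$:
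\begin{enumerate}
\item $R$ accepts $z'$ with probability at least $\beta/2$, and
\item $\mathrm{dist}(z,z')\le\sum_ts_t(z_t)+3\sqrt{m\Lambda}$.
\end{enumerate}
\end{lemma}

For a prefix $y\in Z^t$, let $V(y)$ be the probability that $R$ accepts $y$ followed by $m-t$ uniform symbols. Let $\eta=1/\lceil\sqrt{m/\Lambda}\,\rceil$, so that $\eta\le1/2$.

\begin{mdframed}
\begin{algorithm}[Repair]\label{alg:repair}
Set $K_0=\beta/4$. In round $t=1,\dots,m$:
\begin{enumerate}
\item For each $a\in Z$, compute by sampling an estimate $v(a)$ of $V(z'_1,\dots,z'_{t-1},a)$. Let $a^*$ maximize $v$.
\item Set $\lambda=\eta K_{t-1}$ and $w(a)=\max\{v(a),\,v(a^*)-\lambda\}$. Let $\bar w$ be the mean of $w$. Announce $s_t(a)=(\bar w-w(a))/\lambda$.
\item Read $z_t$. If $v(z_t)<v(a^*)-\lambda$, output $z'_t=a^*$ and set $c_t=1$. Otherwise output $z'_t=z_t$ and set $c_t=0$.
\item Set $Y_t=c_t-s_t(z_t)$ and $K_t=K_{t-1}(1+\eta Y_t)$.
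\end{enumerate}
\end{algorithm}
\end{mdframed}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
The function $w$ takes values in an interval of length $\lambda$. So $s_t$ is a score, and $|s_t|\le1$. If $c_t=1$, then $z_t$ minimizes $w$, so $s_t(z_t)\ge0$. Hence $|Y_t|\le1$ in both cases, and $K_t>0$. These facts hold whatever $R$ does and whatever the estimates are. All numbers involved are rationals of polynomial length.

We take enough samples that, with probability $1-\delta$, all $m|Z|$ estimates are accurate to within $\xi=\beta/(8m)$. Assume that they are. In both cases of Step 3 we have $v(z'_t)=w(z_t)+\lambda c_t$. Let $\bar v$ be the mean of $v$. Since $w\ge v$,
\[
v(z'_t)=\bar w-\lambda s_t(z_t)+\lambda c_t\ \ge\ \bar v+\lambda Y_t=\bar v+K_t-K_{t-1}.
\]
Write $V_t=V(z'_1,\dots,z'_t)$. Then $\bar v\ge V_{t-1}-\xi$ and $V_t\ge v(z'_t)-\xi$, so
\[V_t-K_t\ \ge\ V_{t-1}-K_{t-1}-2\xi .\]
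Since $V_0-K_0\ge3\beta/4$, summing over $t$ gives $V_m\ge K_m+\beta/2$. This proves Item 1.

It also shows that $K_m\le1$, that is, $\sum_t\ln(1+\eta Y_t)\le\Lambda$. As $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$,
\[\sum_tY_t\ \le\ \Lambda/\eta+\eta m\ \le\ 2\sqrt{m\Lambda}+\Lambda\ \le\ 3\sqrt{m\Lambda}.\]
This is Item 2, because $\mathrm{dist}(z,z')=\sum_tc_t$.
\end{proof}

\subsection{From refutation to learning: proof of Theorem~\ref{thm:learn}}

Given $u$, run Algorithm~\ref{alg:repair} on $R(u,\cdot)$ with $Z=\Fits$, $\beta=2/3$ and $\delta=2^{-m}$. A score on $\Fits$ has the form $s_t(b)=p_tb/2$ with $|p_t|\le1$. We call the algorithm that outputs these $p_t$ \emph{the predictor}. It is defined for every $u$. Once its coins are fixed, $p_t$ depends only on $u$ and $b_1,\dots,b_{t-1}$.

Suppose $R$ $\eps$-refutes on $u$. Then with probability $1-2^{-m}$, the repaired string $b'$ is accepted with probability at least $1/3$, which exceeds $1/4$. Since $6\sqrt{\ln 6}\le9$, in this event
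\begin{equation}\label{eq:pred}
\bias(u,b')\le\eps\qquad\text{and}\qquad\|b-b'\|_1\le\sum_tp_tb_t+9\sqrt m .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
\emph{Item 1.} We have $m\cdot\bias(u,b)\le m\cdot\bias(u,b')+\|b-b'\|_1$, so \eqref{eq:pred} gives the regret bound. Taking expectations over the coins, for every $b$,
\begin{equation}\label{eq:exp}
\E\,\frac1m\sum_tp_tb_t\ \ge\ \bias(u,b)-\eps-\frac{10}{\sqrt m}.
\end{equation}
For the converse, run the given predictor and accept if $\sum_tp_tb_t\le3\sqrt m$. For uniform $b$ this sum has mean zero and variance at most $m$, so we accept with probability at least $8/9$. If $\bias(u,b)>\eps+3/\sqrt m$, we accept only if the regret exceeds $\eps m$.

\emph{Item 2.} Given the sample $(u,b)$, pick a uniform $t\in[m]$ and fix the predictor's coins. Let $h(v)$ be the value of $p_t$ when $u_t$ is replaced by $v$. This function does not depend on $(u_t,b_t)$, so we may use $(u_t,b_t)$ as the test example. Hence the expected correlation of $h$ is $\E\frac1m\sum_tp_tb_t$. Now apply \eqref{eq:exp} and the inequality $\E\,\bias(u,b)\ge\sup_f\E[c\,f(v)]$. Samples on which $R$ does not refute cost at most $2\delta$.

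For the converse, let $M=\lceil m/\eps\rceil$ and let $(u,b)$ have length $M$. Train the learner on $m$ independent draws from these $M$ pairs, and let $\kappa=\E\frac1M\sum_jb_jh(u_j)$. Then $\kappa\ge\bias(u,b)-\eps$. Estimate $\kappa$ to within $\eps$ with probability $0.9$, and accept if the estimate is at most $3\eps$. This is sound for bias above $5\eps$.

Now let $b$ be uniform. The drawn indices contribute at most $m/M\le\eps$ to $\kappa$. For fixed draws and coins, the contribution of the other indices has mean zero and second moment at most $1/M$ over $b$. By Jensen's inequality, the same holds after averaging over the draws and coins. So $\kappa\le2\eps$ with probability at least $1-1/(M\eps^2)\ge0.99$, and we accept with probability at least $2/3$.
\end{proof}

\subsection{Amplifying the success probability}

\begin{lemma}\label{lem:amp}
Let $R$ be an algorithm for $d$-XOR or $\CSP(P)$ with $m$ constraints that never accepts an instance of value above $\alpha$. Suppose it accepts a random instance with probability at least $\beta$. Let $3\sqrt{\ln(4/\beta)/m}\le\gamma\le1/2$. Then there is an algorithm making $\poly(n,m,1/\beta)$ calls to $R$ that never accepts an instance of value above $\alpha+2\gamma$, and that accepts a random instance with probability at least $1-3e^{-2\gamma^2m}$.
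\end{lemma}

\begin{proof}
Let $Z$ be the set of all possible constraints, and repair the input $z$ with $\delta=e^{-m}$. Accept if $\mathrm{dist}(z,z')\le2\gamma m$ and $R$ accepts $z'$ in one of $\lceil2m/\beta\rceil$ trials. Changing one constraint changes the value by at most $1/m$, which gives soundness.

For uniform $z$, Fact~\ref{fact:azuma} gives $\sum_ts_t(z_t)\le\gamma m$ except with probability $e^{-2\gamma^2m}$. The conclusions of Lemma~\ref{lem:repair} fail with probability at most $e^{-m}$. If they hold, then all the trials reject with probability at most $e^{-m}$.
\end{proof}

\section{Search and Refutation Are Equivalent on Random Hypergraphs}\label{sec:equiv}

In this section, we prove Theorems~\ref{thm:search} and~\ref{thm:cert}. The main step uses the refuter to replace a sparse instance by a dense one that gives nearly the same value to every assignment. For a random hypergraph, such dense models are classically built from a cut-norm approximation algorithm~\cite{CCF10}. We have only the refuter.

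Let $N=dn$, and split $[N]$ into blocks $V_1,\dots,V_d$ of size $n$. Identify $[n]^d$ with $B=V_1\times\dots\times V_d$, which has density $q=d^{-d}$ in $[N]^d$. For a vector $A$ indexed by $[N]^d$ and for $y\in\Fits^N$, write $A(y)=\sum_CA_Cy_C$. Note that $|A(y)|\le\|A\|_1$. Call $G$ \emph{dense} if it is supported on $B$ and all its entries satisfy $|G_C|\le n^{-d}$. Let $e_C$ be the standard basis vectors.

\begin{lemma}[Dense models from refutation]\label{lem:dense}
Let $m\ge n/\eps^2$, $L\ge\eps^{-2}$ and $M=Lm$. Suppose $R$ $\eps$-refutes $d$-XOR on all but a $\delta$ fraction of $([N]^d)^m$. There is an algorithm making $\poly(n)$ calls to $R$ such that the following holds for all but a $\delta/\eps+e^{-m}$ fraction of the hypergraphs $\cH=(C_1,\dots,C_M)\in B^M$, and for all $\sigma\in\Fits^M$.

Let $F=\frac1M\sum_j\sigma_je_{C_j}$. With probability $1-2^{-n}$, the algorithm outputs a dense $G$ with
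\[|F(y)-G(y)|\le30\eps/q\qquad\text{for all }y\in\Fits^N.\]
If $R$ is a sound $\eps$-refuter, it also outputs a certificate of this inequality.
\end{lemma}

\parhead{Subsampling hides the adversary.}
The signs $\sigma$ may depend on all of $\cH$. However, a subsample of $m$ constraints carries only $m$ adversarial bits, and these cannot reveal much about the remaining edges. Split $[M]$ into buckets $J_1,\dots,J_m$ of size $L$. Below, $\omega$ denotes coins that are independent of $\cH$ and include independent uniform indices $j_t\in J_t$.

\begin{lemma}\label{lem:sample}
Let $L,m\ge\eps^{-2}\ge1$. Suppose that for each $t\in[m]$, and each $\tau$ in a fixed set of size at most $4^m$, we have a function $\phi^\tau_t\colon B\to[-1,1]$ that is determined by $\omega$ and $C_{j_1},\dots,C_{j_m}$. Let
\[D=\max_\tau\frac1m\sum_{t=1}^m\Big(\E_{j\in J_t}\phi_t^\tau(C_j)-\E_{C\in B}\phi_t^\tau(C)\Big).\]
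Then $\E_\omega D\le6\eps$ for all but an $e^{-m}$ fraction of $\cH\in B^M$.
\end{lemma}

\begin{proof}
Fix $\omega$ and the edges $C_{j_t}$. This fixes all the functions. The terms with $j=j_t$ contribute at most $2/L\le2\eps$. The other edges are still independent and uniform. By Fact~\ref{fact:azuma}, for a given $\tau$ they contribute more than $3\eps$ with probability at most $e^{-9\eps^2mL/2}\le e^{-9m/2}$.

A union bound over $\tau$ gives $\Pr_{\cH,\omega}[D>5\eps]\le e^{-3m}$. By Markov's inequality, all but an $e^{-m}$ fraction of $\cH$ have $\Pr_\omega[D>5\eps]\le e^{-2m}$. For these, $\E_\omega D\le5\eps+2e^{-2m}\le6\eps$.
\end{proof}

\parhead{Building the dense model.}
We mix the real constraints with fresh ``ghost'' constraints, and give each ghost the sign opposite to its prediction. The predictor then loses on the ghosts whatever it gains on the real constraints. So the mixture needs few repairs, and the ghosts must cancel the real constraints on every assignment.

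\begin{mdframed}
\begin{algorithm}[One run]\label{alg:run}\mbox{}
\begin{enumerate}
\item Independently for each $t\in[m]$, choose a type and an edge $u_t$:
\begin{itemize}
\item \emph{real}, with probability $q/2$: $u_t=C_{j_t}$;
\item \emph{ghost}, with probability $q/2$: $u_t$ is uniform in $B$;
\item \emph{filler}, with probability $1-q$: $u_t$ is uniform in $[N]^d\setminus B$.
\end{itemize}
\item Run the predictor on $u$. After it outputs $p_t$, give it $b_t=\sigma_{j_t}$ if $t$ is real, $b_t=-\sgn(p_t)$ if $t$ is a ghost, and a uniform sign if $t$ is a filler. Let $b'$ be the repaired string.
\item Let $A=\frac1m\sum_tb_te_{u_t}$. If $R$ accepts $(u,b')$ in one of $m$ trials, let $A'=\frac1m\sum_tb'_te_{u_t}$. Otherwise let $A'=0$.
\end{enumerate}
\end{algorithm}
\end{mdframed}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
Let $\omega$ be all the coins of one run.

\emph{Good hypergraphs.} Over the choice of both $\cH$ and $\omega$, the tuple $u$ is uniform in $([N]^d)^m$, because the buckets are disjoint. So for all but a $\delta/\eps$ fraction of $\cH$, the algorithm $R$ $\eps$-refutes on $u$ with probability at least $1-\eps$ over $\omega$.

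For $\tau\in\Fits^m$ and $C\in B$, consider the run with coins $\omega$ in which $u_t$ is replaced by $C$ and each real position $s<t$ gets the label $\tau_s$. Let $\phi_t^\tau(C)$ be the value of $|p_t|$ in this run. These functions satisfy the hypothesis of Lemma~\ref{lem:sample}, and they do not involve $\sigma$.

Fix an $\cH$ that satisfies both the bound above and the conclusion of Lemma~\ref{lem:sample}, and fix any $\sigma$. All expectations below are over $\omega$.

\emph{The average run.} Real positions contribute $\frac q2F$ to $\E A$, and fillers contribute zero. Hence
\begin{equation}\label{eq:mean}
\E A=\frac q2(F-G^*),\qquad\text{where}\quad G^*_C=n^{-d}\cdot\frac1m\sum_t\E[\sgn(p_t)\mid t\text{ is a ghost and }u_t=C]
\end{equation}
for $C\in B$, and $G^*_C=0$ otherwise. The vector $G^*$ is dense.

\emph{The predictor gains little.} Take $\tau=(\sigma_{j_1},\dots,\sigma_{j_m})$. The function $\phi_t^\tau$ does not depend on the coins of position $t$, namely its type, the index $j_t$, its fresh edge and its filler sign. Fix all the other coins. If $t$ is real, then $p_tb_t\le\phi^\tau_t(C_{j_t})$. If $t$ is a ghost, then $p_tb_t=-\phi_t^\tau(u_t)$. If $t$ is a filler, then $p_tb_t$ has mean zero. Therefore
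\[\E[p_tb_t]\le\frac q2\,\E\Big[\E_{j\in J_t}\phi_t^\tau(C_j)-\E_{C\in B}\phi_t^\tau(C)\Big].\]
Averaging over $t$ gives $\E\frac1m\sum_tp_tb_t\le\frac q2\,\E D\le3\eps$.

\emph{Few repairs.} Call a run \emph{good} if \eqref{eq:pred} holds and a trial accepts in Step 3. A run is bad with probability at most $\eps+2^{-m}+(2/3)^m\le2\eps$. In a good run,
\[\|A-A'\|_1\le\frac1m\sum_tp_tb_t+\frac9{\sqrt m}\qquad\text{and}\qquad A'(y)\le\eps\ \text{ for all }y.\]
In a bad run, $\|A-A'\|_1\le2\le\frac1m\sum_tp_tb_t+3$ and $A'(y)\le1$. For large $n$ we have $9/\sqrt m\le\eps$, so
\begin{equation}\label{eq:close}
\E\|A-A'\|_1\le10\eps\qquad\text{and}\qquad\E A'(y)\le3\eps\ \text{ for all }y.
\end{equation}

\emph{The output.} Let $\bar A$ be the average of $A'$ over $\poly(n)$ independent runs. Apply Fact~\ref{fact:azuma} to each of the $N^d$ entries. With probability $1-2^{-n}$, we get $\|\bar A-\E A'\|_1\le\eps$. In this event, $\bar A(y)\le4\eps$ for all $y$.

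Output the dense $G$ that minimizes $\Delta=\|\bar A-\frac q2(F-G)\|_1$, which can be found one entry at a time. By \eqref{eq:mean} and \eqref{eq:close}, the choice $G^*$ shows that $\Delta\le11\eps$. Hence, for all $y$,
\[F(y)-G(y)\le\frac2q\big(\bar A(y)+\Delta\big)\le30\eps/q .\]
Negating $y$ on $V_1$ negates the left side, so the bound holds in absolute value.

\emph{The certificate.} List the number of runs, the accepted instances $(u,b')$ with the coins on which $R$ accepted them, and $G$. The verifier reruns $R$, recomputes $\bar A$ and $\Delta$, and checks that $\Delta\le11\eps$. If $R$ is sound, this proves that $\bar A(y)\le\eps$ for all $y$. The claimed inequality follows, with no assumption on $\cH$.
\end{proof}

\subsection{Refutation implies search}

\begin{proof}[Proof of Item 1 of Theorems~\ref{thm:search} and~\ref{thm:cert}]
Let $\sigma_j^S=\prod_{i\in S}a_{j,i}$. Then
\[\Psi(x)=\mu+\sum_{S\ne\emptyset}\hat P(S)\cdot\frac1M\sum_j\sigma_j^S\prod_{i\in S}x_{C_{j,i}}.\]
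For each $S\ne\emptyset$ with $\hat P(S)\ne0$, choose a set $S'\supseteq S$ of exactly $d$ positions. The restricted tuples $C_j|_{S'}$ form a random hypergraph in $[n]^d$. Apply Lemma~\ref{lem:dense} to it with the signs $\sigma^S$, and call the two vectors $F_S$ and $G_S$. Let $y^S(x)$ equal $x$ on the blocks that correspond to positions in $S$, and all ones on the other blocks. Then $F_S(y^S(x))$ is the inner average above. So, for all $x$, the polynomial
\[\Gamma(x)=\mu+\sum_S\hat P(S)\,G_S(y^S(x))\qquad\text{satisfies}\qquad|\Psi(x)-\Gamma(x)|\le\zeta:=30\cdot2^{k/2}\eps/q .\]

Substitute $x_i=1-2z_i$ in $n^d\Gamma$ and reduce by $z_i^2=z_i$. A monomial of degree $i$ receives a contribution of size $O_k(1)$ from each of the $O_k(n^{d-i})$ tuples that contain its variables, and nothing from the other tuples. So the result is $O_k(1)$-smooth. Fact~\ref{fact:akk} finds $\hat x$ with $\Gamma(\hat x)\ge\max\Gamma-\eps$, and then $\Psi(\hat x)\ge\val(\Psi)-\eps-2\zeta$. A union bound over $S$ proves Item 1 of Theorem~\ref{thm:search}.

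For Theorem~\ref{thm:cert}, first apply Lemma~\ref{lem:amp} with $\gamma=\eps$. This is allowed because $\eps^2m\ge n$. We get a sound $5\eps$-refuter that rejects a random instance with probability at most $3e^{-2n}$. By Markov's inequality, it $5\eps$-refutes on all but a $9e^{-2n}$ fraction of the hypergraphs. Now argue as above with $5\eps$ in place of $\eps$. The fraction of bad hypergraphs is $O_k(e^{-2n}/\eps+e^{-m})\le e^{-n}$. The verifier checks the certificates of Lemma~\ref{lem:dense} and reruns the deterministic algorithm of Fact~\ref{fact:akk}.
\end{proof}

\subsection{Search implies refutation}

This direction uses the usual translation of XOR constraints into other predicates, as in~\cite{Fei02}.

\begin{proof}[Proof of Item 2 of Theorems~\ref{thm:search} and~\ref{thm:cert}]
Fix $S$ with $|S|=d$ and $\hat P(S)\ne0$. Given a $d$-XOR instance $(u,b)$, place each $u_t$ in the positions $S$ of a $k$-tuple, and fill the other positions with uniform variables. Choose $a_t\in\Fits^k$ uniformly subject to $\prod_{i\in S}a_{t,i}=\sgn(\hat P(S))\,b_t$.

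Let $W=\{w\in\Fits^k:w_S=1\}$. For $w\in W$, let $\Psi_w$ be the instance with literals $a_t\odot w$. The only characters with nonzero mean on $W$ are those of $\emptyset$ and $S$. So for every $x$,
\begin{equation}\label{eq:shift}
\E_{w\in W}\Psi_w(x)=\mu+|\hat P(S)|\cdot\frac1m\sum_tb_tx_{u_t}.
\end{equation}
Run the solver on every $\Psi_w$, and accept if all the returned assignments have value at most $\mu+\eps$.

If $b$ is uniform, then each $\Psi_w$ has uniform literals. So $\val(\Psi_w)\le\mu+\eps$ except with probability $2^ne^{-2\eps^2m}=o(1)$, and we accept with probability $1-o(1)$.

If $\bias(u,b)>2^{k+1}\eps$, then by \eqref{eq:shift} some $\Psi_w$ has value above $\mu+2\eps$. We reject whenever the solver succeeds on that instance. For all but a $10\delta$ fraction of $u$, the solver $\eps$-solves on the extended hypergraph with probability at least $0.9$. For such $u$ we accept with probability at most $0.2$. This proves Item 2 of Theorem~\ref{thm:search}.

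For Theorem~\ref{thm:cert}, accept only if all the certificates also verify. Then we never accept an instance of bias above $2^{k+1}\eps$. When $(u,b)$ is uniform, so is each $\Psi_w$, and we accept with probability $1-o(1)$.
\end{proof}

\section{Weak Refutation and Feige's Hypothesis}\label{sec:weak}

In this section, we prove Theorem~\ref{thm:weak} and Corollary~\ref{cor:feige}. A weak refuter gives the predictor only a small advantage. We extract from it a vector that is slightly correlated with the hidden assignment, and then improve that vector by a majority vote, as in~\cite{BQ09,BHLM26}.

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Let the instance be $(C_j,\sigma_j)_{j\le M}$ with $M=Lm$. Let $x^*$ violate at most a $\theta$ fraction of the constraints. We use the buckets of Section~\ref{sec:equiv}, with $B=[n]^d$.

\emph{A correlated vector.} Run the predictor with $u_t=C_{j_t}$ and $b_t=\sigma_{j_t}$. Let $h_t(C)$ be the value of $p_t$ when $u_t$ is replaced by $C$. This function does not depend on $j_t$. For a $1-o(1)$ fraction of $\cH$, the refuter works on $u$ with probability $1-o(1)$. Since $\E\,\bias(u,b)\ge1-2\theta$, inequality \eqref{eq:exp} gives
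\[\E\,\frac1m\sum_t\E_{j\in J_t}\,h_t(C_j)\sigma_j\ \ge\ \eta-2\theta-o(1).\]
Replacing $\sigma_j$ by $x^*_{C_j}$ costs at most $2\theta$. Next apply Lemma~\ref{lem:sample}, with $\eps=\theta$, to the functions $C\mapsto h_t(C)x_C$. They are indexed by the label string given to the predictor and by $x\in\Fits^n$, so there are $2^{m+n}\le4^m$ indices. We obtain
\[\E\,\frac1m\sum_t\E_{C\in[n]^d}\,h_t(C)x^*_C\ \ge\ \eta-10\theta-o(1)\ \ge\ \eta/2 .\]

Let $\gamma=\eta/4$. With probability at least $\gamma$, some $t$ has $\E_C\,h_t(C)x^*_C\ge\gamma$. In that event, for some $C'\in[n]^{d-1}$, one of the two vectors $y=\pm h_t(\cdot,C')\in[-1,1]^n$ satisfies $\langle y,x^*\rangle\ge\gamma n$. We perform $n$ independent runs and try all these vectors. With probability $1-o(1)$, one of them has this property.

\emph{The vote.} Let $\kappa=2\sqrt{dn/M}\le2\sqrt d\,\theta$. For a $1-o(1)$ fraction of $\cH$, all $z^1,\dots,z^d\in[-1,1]^n$ satisfy
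\begin{equation}\label{eq:disc}
\Big|\frac1M\sum_j\prod_{i=1}^dz^i_{C_{j,i}}-\prod_{i=1}^d\E_{v\in[n]}z^i_v\Big|\le\kappa .
\end{equation}
Indeed, by multilinearity it suffices to check the $2^{dn}$ choices of sign vectors, and Fact~\ref{fact:azuma} with a union bound does so.

Define $\hat x_v=\sgn\big(\sum_{j:\,C_{j,1}=v}\sigma_j\prod_{i\ge2}y_{C_{j,i}}\big)$, and let $E=\{v:\hat x_v\ne x^*_v\}$. Then
\[
0\ \ge\ \frac1M\sum_j1_E(C_{j,1})\,x^*_{C_{j,1}}\sigma_j\prod_{i\ge2}y_{C_{j,i}}\ \ge\ \frac{|E|}n\gamma^{d-1}-\kappa-2\theta .
\]
The second inequality replaces $\sigma_j$ by $x^*_{C_j}$ and applies \eqref{eq:disc} to $1_E$ and $d-1$ copies of $x^*\odot y$. So $|E|/n=O_{d,\eta}(\theta)$. By \eqref{eq:disc} again, at most a $d(|E|/n+\kappa)$ fraction of the constraints meet $E$. Hence $\hat x$ has value $1-O_{d,\eta}(\theta)$. We output the best assignment found.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:feige}]
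Suppose an algorithm accepts a random 3-SAT formula with $O(n)$ clauses with constant probability, and never accepts value above $1-\eta$. (Whether a clause may repeat a variable affects only this constant.) By Lemma~\ref{lem:amp} with $\gamma=\eta/4$, we may assume that it accepts with probability $1-o(1)$ and never accepts value above $1-\eta/2$.

Given a 3-XOR instance, accept if this algorithm accepts all four formulas $\Psi_w$ in \eqref{eq:shift}. Here $\mu=7/8$ and $|\hat P(S)|=1/8$, so an accepted instance has bias at most $1-4\eta$. A random instance is accepted with probability $1-o(1)$. By Markov's inequality, we therefore $(1-4\eta)$-refute on a $1-o(1)$ fraction of the hypergraphs. Apply Theorem~\ref{thm:weak} with a small enough constant $\theta$.
\end{proof}

\section{Planted Search on Worst-Case Hypergraphs}\label{sec:semi}

In this section, we prove Theorem~\ref{thm:semi} and Corollary~\ref{cor:lpn}. Disjoint batches of equations give independent predictions for each equation, and their majority is correct on most equations. By linearity, we can find out \emph{which} equations these are without knowing $x^*$. Gaussian elimination then finishes the job.

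\begin{proof}[Proof of Theorem~\ref{thm:semi}]
Split $[M]$ uniformly at random into $L$ ordered batches of size $m$. For an index $j$ and a batch $i$ that does not contain it, define a \emph{vote} $v_{ij}$ using fresh coins, as follows. Pick $t\in[m]$ and $y\in\F_2^n$ uniformly. Replace the $t$-th row of the batch by $a_j$. Run the predictor, giving it the label $b_l\chi_y(a_l)$ for each earlier row $a_l$. Set $v_{ij}=p_t\,\chi_y(a_j)$.

For a fixed partition, let $\pi_{ij}=\E[v_{ij}\chi_{x^*}(a_j)]$, where the expectation is over the noise and the coins. Let $\pi_j$ be the average of $\pi_{ij}$ over the $L-1$ batches that do not contain $j$.

\emph{The $\pi_j$ can be estimated.} The predictor sees noisy values of $\chi_{x^*+y}$, and $v_{ij}\chi_{x^*}(a_j)=p_t\chi_{x^*+y}(a_j)$. Since $x^*+y$ is uniform, $\pi_j$ does not depend on $x^*$. So we can estimate every $\pi_j$ to within $1/8$ by simulating the noise with $x^*=0$.

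\emph{Most $\pi_j$ are large.} Let the partition and the pair $(i,j)$ be uniform. The modified batch is then a uniform sequence of $m$ distinct indices, independent of $t$. Let $\tilde b$ be its noisy labels, multiplied by $\chi_y$. The noise at position $t$ is independent of $p_t$, and the expected correlation of $\tilde b$ with $\chi_{x^*+y}$ is $\rho$. So \eqref{eq:exp} gives
\[\rho\cdot\E\,\pi_{ij}=\E\,\frac1m\sum_tp_t\tilde b_t\ \ge\ \rho-\eps-\frac{10}{\sqrt m}\ \ge\ \rho-2\eps .\]
Thus $\E[1-\pi_j]\le2\eps/\rho$. By two applications of Markov's inequality, with probability at least $1/2$ over the partition, at most a $16\eps/\rho$ fraction of $j$ have $\pi_j<3/4$.

Let $I$ be the set of $j$ whose estimate is at least $5/8$. Try $O(\log M)$ partitions, and keep the one with the largest $I$. With probability $1-1/(2M)$, we have $|I|\ge(1-16\eps/\rho)M$ and $\pi_j\ge1/2$ for all $j\in I$. So far we have not looked at the labels.

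\emph{Decoding.} For fixed $j$, the votes $v_{ij}$ use disjoint labels and fresh coins, so they are independent. For $j\in I$, Fact~\ref{fact:azuma} shows that $\sgn(\sum_iv_{ij})=\chi_{x^*}(a_j)$ except with probability $e^{-(L-1)/8}\le1/(2M^2)$. By a union bound, we learn $\langle a_j,x^*\rangle$ for all $j\in I$. Output any solution $\hat x$ of these linear equations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lpn}]
We use the following theorem of~\cite{KLM26}. For each constant $\gamma'>0$, there is an algorithm with time $2^{O(n/\log\log n)}$ that outputs an upper bound on the value of any system of $m=n^{1+\gamma'}$ linear equations over $\F_2^n$. For arbitrary left-hand sides and uniform right-hand sides, this bound is at most $1/2+3/\log^{4/3}n$ with high probability.

Take $\gamma'=\gamma/2$. We get an algorithm that $\eps$-refutes on every $u\in(\F_2^n)^m$, with $\eps=6/\log^{4/3}n$. Item 2 follows from Theorem~\ref{thm:learn}. For Item 1, set aside fewer than $m$ coordinates, which is an $o(1)$ fraction, so that $m$ divides the length. Then apply Theorem~\ref{thm:semi}.
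\end{proof}

\end{document}
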